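\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\vol}{\mathrm{vol}}

\title{The Katok-Spatzier conjecture for Cartan actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cone transitive Cartan action of $\R^k$ is algebraic unless one of its time changes has an Anosov flow as a factor. For Cartan actions of $\Z^\ell$ with a transitive Anosov element, we prove the Katok-Spatzier conjecture in its original form. The Anosov elements are not assumed to be dense. We also construct Cartan actions with no totally Cartan time change.
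\end{abstract}

\maketitle

\section{Introduction}

Katok and Spatzier showed that the standard Anosov actions of higher-rank abelian groups have rigid cocycles, few invariant measures of positive entropy, and no nontrivial perturbations \cite{KS94,KS96,KS97}. Their conjecture is the global counterpart of these results: a transitive higher-rank Anosov action without rank one factors should be algebraic.

For $\Z^\ell$-actions on nilmanifolds, a linear model is available from the start. When that model has no rank one factor, smooth conjugacy was proved by Rodriguez Hertz and Wang \cite{RHW}, following \cite{FKS}. On arbitrary manifolds, the classification theorems \cite{KaSp,KaSa,DX,SV} assume a dense set of Anosov elements, or one in every Weyl chamber. We begin with the terminology needed to describe the role of this assumption. Unless otherwise stated, manifolds are closed and connected, and actions are locally free and $C^\infty$.

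\begin{definition}
Let $\alpha:\R^k\times\Z^\ell\curvearrowright X$ have $\R^k$-orbit foliation $\mc O$. An element $a$ is {\it Anosov} if $TX=E^s_a\oplus T\mc O\oplus E^u_a$, where $E^s_a$ and $E^u_a$ are nontrivial invariant bundles that are exponentially contracted by $a$ and $-a$, respectively. The minimal nonzero intersections of stable bundles of Anosov elements are the {\it coarse Lyapunov distributions}. An action with an Anosov element is {\it Cartan} if these are all line bundles. An action is {\it totally Anosov} if the directions of Anosov elements are dense, and {\it totally Cartan} if it is also Cartan. It is {\it cone transitive} if some point has a dense orbit under the elements of an open cone whose closure contains no non-Anosov element other than $0$.
\end{definition}

\begin{definition}
A {\it rank one factor} of $\alpha$ is a submersion $\pi:X\to Y$ with $\dim Y\geq1$, together with a fixed point free flow or a $\Z$-action $\psi$ on $Y$ and a homomorphism $\sigma$ onto $\R$ or $\Z$, such that $\pi\circ\alpha(g)=\psi_{\sigma(g)}\circ\pi$. As in \cite{V}, we may first pass to a finite cover and a finite index subgroup. We call $\alpha$ {\it algebraic} if, with the same allowance, it is $C^\infty$ conjugate to an action by affine maps of a homogeneous space. A {\it time change} of an $\R^k$-action $\alpha$ is an action $\alpha'(g)x=\alpha(\varphi(g,x))x$, where $\varphi$ is $C^\infty$ and each $\varphi(\cdot,x)$ is a diffeomorphism of $\R^k$ fixing $0$.
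\end{definition}

The strongest classification known for Cartan actions is due to Spatzier and Vinhage. In their statement, a rank one factor is a faithful, locally free action of a compact extension of $\R$ or $\Z$. It is {\it Kronecker} if it is an action by translations on a torus, with a single orbit.

\begin{theorem}[{\cite[Main Theorem]{SV}}]\label{thm:SV}
A cone transitive, totally Cartan action of $\R^k\times\Z^\ell$ is algebraic if none of its finite covers has a non-Kronecker $C^\infty$ rank one factor.
\end{theorem}

Vinhage \cite{V} discovered that this fails without the word ``totally''. He found time changes of products of Anosov flows which are Cartan, have no rank one factor, and are not algebraic. Maldonado and Son \cite{MS} have since studied these time changes in detail. Damjanovi\'c and Zhang \cite{DZ} showed that products of Anosov diffeomorphisms cannot be perturbed in this way.

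Vinhage asked three questions about cone transitive $\R^k$-actions. Is an Anosov action algebraic if no time change of it has a rank one factor? Is it algebraic if no submersion carries its orbits onto those of a flow? Does every Cartan action have a totally Cartan time change? Our main theorem answers the first two affirmatively for Cartan actions, with finite covers allowed as above. In the class where Vinhage's counterexamples live, the only way for the conjecture to fail is that a time change hides a factor.

\begin{theorem}\label{thm:main}
Let $\alpha:\R^k\curvearrowright X$ be a cone transitive Cartan action. Then exactly one of the following holds.
\begin{enumerate}
\item Some time change of $\alpha$ has a rank one factor which is an Anosov flow on a 3-manifold.
\item The action $\alpha$ is totally Cartan and algebraic. On each of its finite covers, every real-valued H\"older cocycle is cohomologous to a constant one.
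\end{enumerate}
\end{theorem}

For discrete groups the conjecture needs no correction.

\begin{theorem}\label{thm:discrete}
A Cartan action of $\Z^\ell$ which contains a transitive Anosov diffeomorphism and has no rank one factor is algebraic.
\end{theorem}

One might hope to deduce Theorem \ref{thm:main} from a positive answer to the third question. That answer is negative. In addition, Theorem \ref{thm:discrete} does not extend to $\R\times\Z^\ell$, a case left open in \cite[Section 1]{SV}.

\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item For every $k\ge2$, there is a volume-preserving, cone transitive Cartan action of $\R^k$ with no totally Anosov time change.
\item There is a volume-preserving Cartan action of $\R\times\Z$ on a 5-manifold which has no rank one factor and is not algebraic.
\end{enumerate}
\end{theorem}

The arguments of \cite{SV} use the subgroups on which a Lyapunov exponent vanishes. For a general Cartan action these kernels vary from one invariant measure to another, so there are no such subgroups. We study cocycles instead. In Section \ref{sec:measures} we attach measures on unstable leaves to an arbitrary H\"older cocycle, and show that at every point they are products of measures on coarse Lyapunov leaves. If all the factors are always Lebesgue measures, every cocycle is trivial. This applies to the derivative cocycles, so the action is totally Cartan and Theorem \ref{thm:SV} can be used. If some factor is not Lebesgue, its shape is a nonconstant continuous invariant. In Section \ref{sec:factors} we build a smooth Anosov flow from this invariant.

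Several ingredients are adapted from earlier work. The construction of the measures is that of Margulis \cite{Ma}, which Carrasco and Rodriguez Hertz \cite{CRH} developed for Anosov elements and certain potentials. The product argument follows Einsiedler and Katok \cite{EK}, and it is run along the synchronizing time change of \cite{KKRH}. Words in flows along coarse Lyapunov foliations are a central tool of \cite{SV}, where rank one factors are constructed in the totally Cartan case.

\section{Cartan actions and coarse Lyapunov flows}\label{sec:flows}

In Sections \ref{sec:flows}--\ref{sec:factors} we consider a Cartan action of $A=\R^k$ on $X$, written $(g,x)\mapsto gx$. We assume that {\it compact orbits are dense and the coarse Lyapunov distributions are oriented}. The first property follows from cone transitivity (\cite[Lemma 4.17]{SV}, \cite[Lemma 3.2]{V}) and passes to finite covers. The second holds on a finite cover.

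We use the following standard facts; see \cite{HPS}, \cite[Section 4.1]{SV} and \cite[Section 3]{V}. There is an invariant H\"older splitting $TX=T\mc O\oplus\bigoplus_{\lambda\in\Delta}E^\lambda$ into coarse Lyapunov distributions. We call the indices {\it weights}. Each intersection of stable bundles of Anosov elements is tangent to an invariant continuous foliation with uniformly $C^\infty$ leaves. The foliation tangent to $E^\lambda$ is denoted by $W^\lambda$.

Each Anosov element gives each weight a sign, according to whether it expands or contracts $E^\lambda$. Distinct weights get different signs from some Anosov element. Hence, given $\chi$, at most one weight always has the sign opposite to that of $\chi$. If it exists, we call it $-\chi$. No relation between Lyapunov exponents is implied.

Fix an Anosov element $a$. Let $W^s,W^u$ be its strong foliations and $W^{cs},W^{cu}$ its weak foliations. Let $\Delta^+$ and $\Delta^-$ be the weights it expands and contracts. A {\it cocycle} is a continuous function $\beta:A\times X\to\R$ with $\beta(g+g',x)=\beta(g,x)+\beta(g',gx)$. Two cocycles are {\it cohomologous} if they differ by $u(gx)-u(x)$ with $u$ continuous. We write $\partial_a\beta(x)=\frac{d}{dt}\big|_{t=0}\beta(ta,x)$ when this derivative exists.

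A smooth Riemannian metric defines H\"older cocycles
\[ c_\lambda(g,x)=\log\|dg|_{E^\lambda(x)}\|,\qquad c=(c_\lambda)_{\lambda\in\Delta}. \]
After averaging the metric over a long segment of $\R a$, we have $\pm\partial_ac_\lambda>0$ for $\lambda\in\Delta^\pm$.

\begin{lemma}\label{lem:minimal}
A nonempty closed $A$-invariant set $Z$ which is saturated by $W^s$, or by $W^u$, equals $X$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is saturated by $W^s$. If $x$ is near $Z$, then $W^u(x)$ meets $Z$. If $Ax$ is compact, the backward $a$-orbit of an intersection point accumulates on $Ax$, so $x\in Z$. Such points $x$ are dense, so $Z$ is open as well as closed. The other case is symmetric.
\end{proof}

For a H\"older cocycle $\beta$ and $y\in W^s(x)$, put
\[ h^s_\beta(x,y)=\lim_{t\to+\infty}\big(\beta(ta,x)-\beta(ta,y)\big). \]
Define $h^u_\beta(x,y)$ for $y\in W^u(x)$ by letting $t\to-\infty$. These functions are continuous on pairs at bounded leafwise distance. Both satisfy
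\begin{equation}\label{eq:hol}
h(x,z)=h(x,y)+h(y,z),\qquad h(gx,gy)=h(x,y)+\beta(g,y)-\beta(g,x).
\end{equation}

A {\it frame} at $x$ is a choice of a positive vector $v_\lambda\in E^\lambda(x)$ for every weight. Let $P$ be the space of frames, $\bar p$ the base point of $p\in P$, and $e(x)=(e_\lambda(x))$ the unit frame at $x$. The group $A$ acts on $P$ by derivatives. For $\tau\in\R^\Delta$, the {\it dilation} $\delta_\tau$ multiplies each $v_\lambda$ by $e^{\tau_\lambda}$.

We transport frames along stable and unstable leaves by the linear maps $e_\lambda(x)\mapsto \exp(h_{c_\lambda}(x,y))\,e_\lambda(y)$. By \eqref{eq:hol}, this transport is path independent within a leaf and commutes with $A$. Let $\phi^\lambda_t$ be the flow on $P$ which transports a frame along $W^\lambda$, with velocity equal to its own vector $v_\lambda$. Then
\begin{equation}\label{eq:relations}
g\phi^\lambda_t=\phi^\lambda_tg,\qquad \phi^\lambda_t\delta_\tau=\delta_\tau\phi^\lambda_{e^{\tau_\lambda}t},\qquad g\,e(x)=\delta_{c(g,x)}e(gx).
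\end{equation}
These relations reduce long times to short ones, so the flow is complete and continuous. The curve $t\mapsto\overline{\phi^\lambda_tp}$ is the nonstationary linearization of $W^\lambda(\bar p)$ \cite{KL}. It is $C^\infty$, with derivatives continuous in $(t,p)$, because the limit defining $h_{c_\lambda}$ converges with all derivatives along $W^\lambda$.

A {\it word} $w$ is a finite composition of maps $\phi^\lambda_t$. We write $w^\tau$ for the word in which each $\phi^\lambda_t$ is replaced by $\phi^\lambda_{e^{\tau_\lambda}t}$, so that $w\delta_\tau=\delta_\tau w^\tau$.

Choose Anosov elements $a=a_1,a_2,\dots,a_r$ which separate the weights. Splitting successively by their signs organizes subsets of $\Delta^+$ into a binary tree. Each vertex corresponds to an intersection of stable foliations. An order on $\Delta^+$ is {\it admissible} if every vertex is an interval, and likewise for $\Delta^-$. Any given weight can be put first, or last, in an admissible order. For an ordered list $\lambda_1,\dots,\lambda_n$, write $\Phi_t=\phi^{\lambda_n}_{t_n}\cdots\phi^{\lambda_1}_{t_1}$.

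\begin{lemma}\label{lem:coords}
\begin{enumerate}
\item For an admissible order on $\Delta^+$, the map $t\mapsto\overline{\Phi_tp}$ is a homeomorphism $\R^{\Delta^+}\to W^u(\bar p)$. If $w$ is a word in the flows of $\Delta^+$, there is a unique $T(w,p)$ with $wp=\Phi_{T(w,p)}p$. It depends continuously on $p$ and on the times in $w$. The same holds for $\Delta^-$ and $W^s$.
\item Order $\Delta$ by an admissible order on $\Delta^-$, followed by one on $\Delta^+$. Then $(g,\tau,t)\mapsto g\delta_\tau\Phi_tp$ is a homeomorphism from a cube about $0$ onto a neighborhood of $p$, uniformly for $p$ in compact sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mc F_1,\mc F_2$ be the two children of a foliation $\mc F$ in the tree. They are transverse and complementary within each leaf of $\mc F$. In such a leaf, every $\mc F_1$-leaf meets every $\mc F_2$-leaf exactly once. Indeed, applying $-ta$ with $t$ large reduces both existence and uniqueness to the local product structure. It also shows that the intersection varies continuously. Now (1) follows by induction on the tree and path independence of the transport. Part (2) follows from (1) and the local product structure of $W^s$, $W^u$ and $\mc O$.
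\end{proof}

The next lemma is our substitute for the kernel of a Lyapunov exponent. The condition $\lambda\ne\pm\chi$ means $\lambda\neq\chi$ when $-\chi$ does not exist.

\begin{lemma}\label{lem:paths}
Let $\lambda\neq\pm\chi$.
\begin{enumerate}
\item For every $x$ there is a continuous path $(g_r)_{r\geq0}$ in $A$, starting at $0$, such that $c_\lambda(g_r,x)\to-\infty$ and $c_\chi(g_r,x)$ is bounded independently of $r$ and $x$. There is another such path with $c_\lambda(g_r,x)\to+\infty$.
\item Let $\Omega$ be a set of weights such that each $c_\eta$, $\eta\in\Omega$, is bounded on every subset of $A\times X$ on which $c_\chi$ is bounded. Let $f$ be a continuous $A$-invariant map from $P$ to a metric space, depending only on the base point and on the vectors $v_\eta$, $\eta\in\Omega$. Then $f\circ\phi^\lambda_t=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are Anosov elements $b$ and $b'$ which give $(\chi,\lambda)$ the signs $(+,-)$ and $(-,-)$. Replace them by large multiples. Build the path one segment at a time, adding $b$ if the current value of $c_\chi$ is negative and $b'$ otherwise. For the second path use $-b'$ and $-b$. This proves (1).

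For (2), follow the first path from $\bar p$. Write $g_rp=\delta_{\tau(r)}p_r$, where $p_r$ stays in a compact set and $\tau_\eta(r)=0$ for $\eta\in\Omega$. Then $f(p)=f(p_r)$ and $f(\phi^\lambda_tp)=f(\phi^\lambda_{t_r}p_r)$, where $t_r=e^{\tau_\lambda(r)}t\to0$. The claim follows from uniform continuity.
\end{proof}

\section{Cocycles and invariant measures}\label{sec:measures}

Radon measures are given the vague topology. Recall that disintegrating a measure on $X$ in the charts of a continuous foliation gives a {\it leafwise measure} on almost every leaf. It is a Radon measure defined up to a scalar.

\begin{proposition}\label{prop:gibbs}
Let $\beta$ be a H\"older cocycle. There are a linear functional $L$ on $A$, a fully supported ergodic $A$-invariant probability measure $\mu$, and for every $x\in X$ a fully supported Radon measure $m_x$ on $W^u(x)$, such that:
\begin{enumerate}
\item $g^*m_{gx}=e^{\beta(g,x)+L(g)}m_x$;
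\item in the coordinates of Lemma \ref{lem:coords}(1), $m_{\bar p}$ depends continuously on $p$;
\item the measures $m_x$ are the leafwise measures of $\mu$ along $W^u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider Radon measures on the disjoint union of the leaves of $W^{cu}$. Let $\mc C$ be the cone of those $\xi$ which satisfy
\[ d(\hol^*\xi)(x)=e^{h^s_\beta(x,\hol(x))}d\xi(x) \]
for every holonomy map $\hol$ of $W^s$. By \eqref{eq:hol}, the commuting operators $\mc L_g\xi=e^{-\beta(g,\cdot)}g^*\xi$ preserve $\mc C$. Choose a compactly supported continuous function $f_0\geq0$ on the disjoint union such that $\{f_0>0\}$ meets every leaf of $W^s$. Any compact set $K$ is covered by finitely many holonomy images of compact parts of $\{f_0>0\}$. Hence $\xi(K)\le C_K\xi(f_0)$ on $\mc C$, and $\{\xi\in\mc C:\xi(f_0)=1\}$ is compact.

This set is nonempty. Let $\vol$ be leafwise volume. Stable holonomies are absolutely continuous, and their Jacobians tend uniformly to $1$ as the holonomy paths shrink \cite{PS}. So the Jacobian of a fixed holonomy with respect to $\mc L_{ta}\vol$ tends locally uniformly to $e^{h^s_\beta}$ as $t\to\infty$. The normalized measures $\mc L_{ta}\vol$, $t\geq0$, therefore obey bounds of the above form, and their accumulation points lie in $\mc C$.

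By compactness, there is a minimal nonzero closed convex subcone of $\mc C$ invariant under all $\mc L_g$. By the Schauder-Tychonoff theorem, each $\mc L_g$ has an eigenvector in it. The elements of the subcone with that eigenvalue form an invariant subcone, so $\mc L_g$ is scalar on the minimal one. We obtain $\xi\neq0$ in $\mc C$ with
\[ g^*\xi=e^{\beta(g,\cdot)+L(g)}\xi . \]
Here $L$ is additive and continuous, hence linear. The support of $\xi$ is $A$-invariant, $W^s$-saturated and leafwise closed. So it is closed in $X$, and it equals $X$ by Lemma \ref{lem:minimal}.

In the coordinates $(g,y)\mapsto gy$, with $y$ in a leaf of $W^u$, we have $d\xi=e^{\beta(g,y)+L(g)}dg\,d\xi^u(y)$. This defines fully supported measures $\xi^u$ on all unstable leaves, and $g^*\xi^u=e^{\beta(g,\cdot)+L(g)}\xi^u$. A $W^{cs}$-holonomy between unstable leaves is a $W^s$-holonomy followed by a displacement along orbits. Its Jacobian with respect to $\xi^u$ is therefore continuous and positive, and it tends uniformly to $1$ as the holonomy paths shrink. Thus $m_x=e^{-h^u_\beta(x,\cdot)}\xi^u$ satisfies (2). It satisfies (1) by \eqref{eq:hol}.

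The same construction for $-a$ and $-\beta$ gives measures $\zeta$ on the leaves of $W^{cs}$ and $\zeta^s$ on the leaves of $W^s$. Unstable holonomies have Jacobian $e^{-h^u_\beta}$ with respect to $\zeta$, and $g^*\zeta=e^{-\beta(g,\cdot)-L'(g)}\zeta$ for a linear $L'$. In a foliation box for $W^u$, define $\mu=\int m_x\,d\zeta(x)$, integrating over a weak stable transversal. Since $m_y=e^{h^u_\beta(x,y)}m_x$, this does not depend on the transversal. We obtain a finite, fully supported measure on $X$ satisfying (3) and $g^*\mu=e^{L(g)-L'(g)}\mu$. Finiteness forces $L=L'$, so $\mu$ is invariant, and we normalize it.

Locally, $\mu$ is equivalent to $\xi^u\times\zeta^s\times dg$. An invariant function is almost everywhere constant along $W^s$, $W^u$ and $\mc O$. By the Hopf argument it is locally constant almost everywhere, so $\mu$ is ergodic.
\end{proof}

Let $\mc M$ be the space of nonzero Radon measures on $\R$ modulo scalars. It is Hausdorff and second countable. The group $\Aff$ of increasing affine maps of $\R$ acts on it, and we write $S-t$ and $rS$ for translates and dilates of $S\in\mc M$.

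\begin{definition}
An {\it invariant system} along $\chi$ is a continuous map $S:P\to\mc M$ whose values have full support, such that
\begin{equation}\label{eq:system}
S(gp)=S(p),\qquad S(\delta_\tau p)=e^{-\tau_\chi}S(p),\qquad S(\phi^\chi_tp)=S(p)-t .
\end{equation}
The {\it trivial} system is identically equal to Lebesgue measure. A weight $\chi\in\Delta^+$ is {\it flexible} if it has a nontrivial invariant system.
\end{definition}

Fix $\beta$ and the objects of Proposition \ref{prop:gibbs}. We will show that $m_x$ is a product of invariant systems.

The linear functionals $\lambda_\mu(g)=\int c_\lambda(g,\cdot)\,d\mu$, $\lambda\in\Delta^+$, are positive at $a$ and are separated by signs. So no two are proportional. Choose $b_0\in A$ such that the ratios $\lambda_\mu(b_0)/\lambda_\mu(a)$ are distinct. Number $\Delta^+$ as $\lambda_1,\dots,\lambda_n$ so that these ratios are $r_1<\dots<r_n$. This order need not be admissible. We abbreviate $c_{\lambda_j}$ and $\phi^{\lambda_j}$ to $c_j$ and $\phi^j$.

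Fix $j$ and put $b_j=b_0-r_ja$. Since $\partial_ac_j>0$, there is a unique $g_s(x)\in sb_j+\R a$ with $c_j(g_s(x),x)=0$. Then $\kappa_s(x)=g_s(x)x$ is a continuous flow.

\begin{lemma}\label{lem:sync}
The flow $\kappa$ preserves the measure $(\partial_ac_j)\mu$. For $\mu$-almost every $x$, as $s\to\infty$, the quantity $c_i(g_s(x),x)$ tends to $-\infty$ if $i<j$, and to $+\infty$ if $i>j$.
\end{lemma}

\begin{proof}
The action $g(x,r)=(gx,r+c_j(g,x))$ on $X\times\R$ preserves $\mu\times dr$. In the coordinates $(x,t)\mapsto(ta)(x,0)$, this measure is $(\partial_ac_j)\mu\times dt$. In these coordinates $sb_j$ acts by $\kappa_s$ on $X$ and by translations on the fibers. This proves the first claim.

For each $g$, the limit of $c_i(tg,x)/t$ exists almost everywhere and is $A$-invariant, so it equals $(\lambda_i)_\mu(g)$. Apply this to a countable dense set of $g$. Since $c_i$ is uniformly Lipschitz in $g$, we get $c_i(g,x)=(\lambda_i)_\mu(g)+o(|g|)$ for almost every $x$. Now $(\lambda_i)_\mu(b_j)=(r_i-r_j)(\lambda_i)_\mu(a)$. Taking $i=j$ gives $g_s(x)=sb_j+o(s)$, and the second claim follows.
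\end{proof}

Let $G_j$ be the group generated by the flows $\phi^1,\dots,\phi^j$, with $G_0$ trivial. Let $T(w,p)$ refer to a fixed admissible order on $\Delta^+$.

\begin{lemma}\label{lem:words}
Let $w$ be a word in $\phi^1,\dots,\phi^j$, and let $t$ be the sum of its $\phi^j$-times. For every $p\in P$, the $\lambda_j$-coordinate of $T(w,p)$ is $t$, and its $\lambda_i$-coordinate is zero for $i>j$.
\end{lemma}

\begin{proof}
By dilation, continuity and full support, we may assume $p=e(x)$ with $x$ as in Lemma \ref{lem:sync}. Let $\tau(s)=c(g_s(x),x)$. By \eqref{eq:relations}, with coordinatewise multiplication,
\[ e^{\tau(s)}T(w,p)=T\big(w^{\tau(s)},e(\kappa_sx)\big). \]
In $w^{\tau(s)}$, the $\phi^j$-times are unchanged and the other times tend to zero. So the right side tends to the vector whose $\lambda_j$-coordinate is $t$ and whose other coordinates vanish. Since $\tau_j(s)=0$ and $\tau_i(s)\to+\infty$ for $i>j$, the lemma follows.
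\end{proof}

It follows that, in the admissible coordinates, the orbit $G_jp$ is the coordinate subspace of $\lambda_1,\dots,\lambda_j$. It is the disjoint union over $t\in\R$ of the sets
\[ \phi^j_tG_{j-1}p=G_{j-1}\phi^j_tp . \]
By induction,
\[ \Psi^j_p(t_1,\dots,t_j)=\phi^j_{t_j}\cdots\phi^1_{t_1}p \]
is a bijection $\R^j\to G_jp$. By invariance of domain, the change to admissible coordinates is a homeomorphism of $P\times\R^j$. The same is true of the product in the reverse order. In the coordinates $\phi^1_{t_1}\cdots\phi^n_{t_n}p$, the $G_j$-orbits are parallel affine subspaces. Their projections to $X$ therefore form nested continuous foliations $\mc F_1\subset\dots\subset\mc F_n=W^u$. In the coordinates $\Psi^j_p$ on $\R^{j-1}\times\R$, the leaves of $\mc F_{j-1}$ are horizontal and those of $W^{\lambda_j}$ are vertical.

Let $M_j(p)\in\mc M$ be the leafwise measure of $\mu$ on $W^{\lambda_j}(\bar p)$, in the parameter $t\mapsto\overline{\phi^j_tp}$. We may take $M_j$ to be defined over a conull set saturated by $A$ and $W^{\lambda_j}$, and to satisfy \eqref{eq:system} exactly there. To arrange this, first disintegrate along the foliation with leaves $AW^{\lambda_j}(x)$. Almost all of its leafwise measures are $A$-invariant, so they have the form $dg\times M_j(p)$.

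\begin{lemma}\label{lem:EK}
There is a conull set $X_0\subset X$ with the following property. If $q'=\phi^j_twq$ with $w\in G_{j-1}$, and $q,q'$ both lie over $X_0$, then $M_j(q')=M_j(q)-t$.
\end{lemma}

\begin{proof}
By Lusin's theorem, there are increasing compact sets $K_m$, with $\mu(K_m)\to1$, over which $M_j$ is continuous. Let $X_0$ consist of the points where $M_j$ is defined, where Lemma \ref{lem:sync} holds, and whose forward $\kappa$-orbit spends asymptotically more than half its time in some $K_m$. It is conull by the ergodic theorem.

We may assume $q=e(x)$. Let $x'=\bar q'$. There are $m$ and $s_i\to\infty$ such that $\kappa_{s_i}x$ and $\kappa_{s_i}x'$ both lie in $K_m$. Put $g_i=g_{s_i}(x)$, $\tau(i)=c(g_i,x)$, and
\[ q_i=\delta_{-\tau(i)}g_iq=e(\kappa_{s_i}x),\qquad q_i'=\delta_{-\tau(i)}g_iq'=\phi^j_tw^{\tau(i)}q_i . \]
Along a subsequence, $q_i\to q_\infty$ and $q'_i\to\phi^j_tq_\infty$. Since $\tau_j(i)=0$, we have $M_j(q_i)=M_j(q)$ and $M_j(q'_i)=M_j(q')$.

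Convergence of $q'_i$ implies that $c_j(g_i,x')$ is bounded. Thus $g_i-g_{s_i}(x')$ is a bounded multiple of $a$. The frames $q_i'$ therefore lie over a compact set of the form $([-R,R]a)K_m$, over which $M_j$ is continuous by \eqref{eq:system}. Passing to the limit,
\[ M_j(q')=M_j(\phi^j_tq_\infty)=M_j(q_\infty)-t=M_j(q)-t. \qedhere \]
\end{proof}

Let $\nu_p$ be the measure $m_{\bar p}$ in the coordinates $\Psi^n_p$. It depends continuously on $p$.

\begin{proposition}\label{prop:product}
There are invariant systems $S_j$ along $\lambda_j$ such that, for every $p\in P$, the measure $\nu_p$ is proportional to $S_1(p)\times\dots\times S_n(p)$.
\end{proposition}

\begin{proof}
We use descending induction, starting from $\nu^n_p=\nu_p$. Suppose that $\nu^j_p$ is a continuous family of fully supported measures on $\R^j$, modulo scalars. Suppose also that, for almost every base point, it is the leafwise measure of $\mu$ along $\mc F_j$ in the coordinates $\Psi^j_p$.

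For typical $p$, the leafwise measures of $\nu^j_p$ along vertical lines are those of $\mu$ along $W^{\lambda_j}$. Also, $p$ and $\nu^j_p$-almost every point lie over $X_0$. By Lemma \ref{lem:EK}, almost every vertical line then carries the same class $M_j(p)$. So $\nu^j_p$ is a product with second factor $M_j(p)$.

Being a product is a closed condition, and the factors depend continuously on the measure. Since $\mu$ has full support, we obtain
\[ \nu^j_p=\nu^{j-1}_p\times S_j(p)\qquad\text{for all }p, \]
with continuous, fully supported factors, and $S_j=M_j$ almost everywhere. The first two identities of \eqref{eq:system} are inherited from $\nu_p$. The third holds for almost every $p$ and $S_j(p)$-almost every $t$. Such pairs are dense, so it always holds.

Finally, the horizontal leafwise measures of a product are given by its first factor. Moving the center $p$ within its $G_j$-orbit preserves the horizontal and vertical foliations. So $\nu^{j-1}_p$ is almost everywhere the leafwise measure along $\mc F_{j-1}$, and the induction continues.
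\end{proof}

Let $I=(-1,1)$. For an invariant system $S$ along $\lambda$, put
\[ J_S(g,x)=\log\frac{S(e(x))(I)}{S(e(x))(e^{-c_\lambda(g,x)}I)} . \]
The function $u(x)=\log\nu_{e(x)}(I^n)$ is bounded, by continuity and full support of $\nu_p$. By Proposition \ref{prop:gibbs}(1) and \eqref{eq:relations},
\[ \nu_{e(gx)}(I^n)=e^{\beta(g,x)+L(g)}\,\nu_{e(x)}\Big(\prod_je^{-c_j(g,x)}I\Big). \]
Proposition \ref{prop:product} turns this into
\begin{equation}\label{eq:decomposition}
\beta(g,x)+L(g)=\sum_{j=1}^nJ_{S_j}(g,x)+u(gx)-u(x).
\end{equation}

\begin{corollary}\label{cor:rigid}
If no weight in $\Delta^+$ is flexible, every H\"older cocycle is cohomologous to a linear functional, and the action is totally Cartan.
\end{corollary}

\begin{proof}
All the $S_j$ are trivial, so $J_{S_j}=c_j$ and $u$ is continuous. Subtract the identity \eqref{eq:decomposition} for the zero cocycle from the one for $\beta$. This proves the first claim. In particular, each $c_\lambda$, $\lambda\in\Delta$, is cohomologous to a linear functional, which is nonzero at $a$. Every element outside the kernels of these functionals is Anosov.
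\end{proof}

\section{Rank one factors and flexible weights}\label{sec:factors}

This section proves the other half of the dichotomy.

\begin{theorem}\label{thm:factor}
Let $\chi\in\Delta^+$ be flexible. Then $-\chi$ exists. There are a $C^\infty$ Anosov flow $\psi$ on a 3-manifold $Y$, a $C^\infty$ submersion $\pi:X\to Y$, and a $C^\infty$ cocycle $\sigma$ with $\partial_a\sigma>0$, such that
\[ \pi(gx)=\psi_{\sigma(g,x)}\pi(x). \]
The derivative of $\pi$ maps $E^\chi\oplus E^{-\chi}$ isomorphically onto the normal bundle of the flow. Given a finite group of isometries of $X$ commuting with $A$, one can take $\sigma$ to be invariant under it.
\end{theorem}

Fix a nontrivial invariant system $S$ along $\chi$. Every frame can be moved by $\R a$ so that $\|v_\chi\|=1$. Hence $S(P)=S(e(X))$. This set is compact, metrizable and $\Aff$-invariant. By Lemma \ref{lem:paths}(2), $S$ is invariant under $\phi^\lambda$ for $\lambda\neq\pm\chi$.

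\begin{lemma}\label{lem:nosym}
No value of $S$ is fixed by a nonzero translation, or by all the dilations $t\mapsto rt$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of $x$ such that $S(e(x))$ is fixed by all translations. It is closed and $A$-invariant. It is saturated by $W^\lambda$ for every $\lambda\in\Delta^+$, hence by $W^u$. If it is nonempty, then $Z=X$. In that case $S(e(x))$ is the class of $e^{\gamma(x)t}dt$ for a continuous function $\gamma$. Since $\gamma(x)=e^{c_\chi(g,x)}\gamma(gx)$ and $\gamma$ is bounded, $\gamma=0$, and $S$ is trivial. So $Z$ is empty.

If a value of $S$ is fixed by a nonzero translation, its dilates are fixed by arbitrarily small ones. A limit of these dilates in $S(P)$ is fixed by all translations, which is impossible. If a value is fixed by all dilations, its restriction to $(0,\infty)$ is a multiple of $t^\gamma dt$ for some $\gamma$. Magnifying about $t=1$ then shows that Lebesgue measure lies in $S(P)$, which is again impossible.
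\end{proof}

\begin{lemma}\label{lem:opposite}
The weight $-\chi$ exists, and $S$ is nonconstant on every orbit of $\phi^{-\chi}$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of $x$ such that $S$ is constant on the frames obtained by transporting $e(x)$ along $W^s(x)$. By \eqref{eq:system}, the choice of initial frame is immaterial. So $Z$ is closed, $A$-invariant and saturated by $W^s$. If the lemma fails, $Z$ is nonempty. This follows from Lemma \ref{lem:coords}(1) for $\Delta^-$, with $-\chi$ placed first if it exists. Then $Z=X$, and $S$ is invariant under every $\phi^\lambda$ with $\lambda\neq\chi$.

By Lemma \ref{lem:coords}(2), the values of $S$ at nearby frames differ by elements of $\Aff$ near the identity. Fix $p$. As $e(X)$ is compact and connected, $S(P)\subset K\cdot S(p)$ for a compact set $K\subset\Aff$. Thus $\Aff=KH$, where $H$ is the stabilizer of $S(p)$. By Lemma \ref{lem:nosym}, $H$ contains no nonzero translation. So it is abelian and fixes a point $t_0\in\R$. But then $\R=Kt_0$ is compact, a contradiction.
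\end{proof}

Write $\phi^\pm=\phi^{\pm\chi}$. We identify $\R^2$ with the vectors in $\R^\Delta$ supported on $(\chi,-\chi)$. Let $\mc I$ be the set of continuous $A$-invariant functions $P\to\R$ which depend only on the base point and on $v_\chi,v_{-\chi}$.

\begin{lemma}\label{lem:rho}
There is $\rho\in\mc I$ with $\rho(\delta_{(0,r)}p)=\rho(p)+r$. Consequently, $c_{-\chi}$ is bounded on every set on which $c_\chi$ is bounded.
\end{lemma}

\begin{proof}
Choose a metric $d$ on $S(P)$ and put $D(s,p)=d(S(\phi^-_sp),S(p))$. The function $\sup_sD(s,p)$ is positive and lower semicontinuous. It is $A$-invariant and depends only on $(\bar p,v_\chi)$. So it takes all its values on $e(X)$, and it exceeds some $\ve>0$ everywhere. Define
\[ \rho(p)=\log\sup_{s\neq0}\frac{\max\{D(s,p)-\ve,0\}}{|s|}. \]
The quotient vanishes for small $s$ and tends to zero for large $|s|$, locally uniformly in $p$. So $\rho$ is finite and continuous. Its scaling property follows from \eqref{eq:relations}. The last claim follows from
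\[ \rho(e(x))=\rho(g\,e(x))=\rho\big(\delta_{(c_\chi(g,x),0)}e(gx)\big)+c_{-\chi}(g,x). \qedhere \]
\end{proof}

From now on, we use Lemma \ref{lem:coords}(2) with $-\chi$ last in $\Delta^-$ and $\chi$ first in $\Delta^+$. Thus
\begin{equation}\label{eq:order}
\Phi_t=w_2\,\phi^+_u\phi^-_s\,w_1,\qquad u=t_\chi,\quad s=t_{-\chi},
\end{equation}
where $w_1,w_2$ are words in the remaining flows.

We also use Journ\'e's lemma \cite{J}: a function which is uniformly $C^\infty$ along two transverse, complementary continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$. The resulting bounds are uniform, so the lemma can be applied successively along the trees of Section \ref{sec:flows}. Hence a function on an open subset of $X$ is $C^\infty$ if it is locally uniformly $C^\infty$ along $\mc O$ and along every $W^\lambda$.

\begin{lemma}\label{lem:center}
Let $p$ lie in a fixed compact set. If $w$ is a word of length at most four in $\phi^\pm$ with sufficiently small times, then
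\[ wp=g\delta_\tau\phi^+_u\phi^-_sp, \]
where $g,\tau,u,s$ are small and depend continuously on the data. For small $\ve$, the image $\Sigma$ of $\{\phi^+_u\phi^-_sp:|u|,|s|<\ve\}$ in the local leaf space of $\mc O$ is an embedded $C^\infty$ surface, tangent to the image of $E^\chi\oplus E^{-\chi}$.
\end{lemma}

\begin{proof}
We may assume $p=e(x)$. Write $wp=g\delta_\tau\Phi_tp$. For $\lambda\neq\pm\chi$, take the path of Lemma \ref{lem:paths}(1) along which $c_\lambda\to+\infty$, and put $c(r)=c(g_r,x)$. Then
\[ w^{c(r)}e(g_rx)=g\delta_\tau\Phi_{e^{c(r)}t}\,e(g_rx). \]
By Lemma \ref{lem:rho}, the times of $w^{c(r)}$ stay uniformly small. So the local coordinates of the left side, centered at $e(g_rx)$, stay in a cube of half the size of the one in Lemma \ref{lem:coords}(2). By uniqueness of coordinates and continuity in $r$, the vector $e^{c(r)}t$ cannot leave the smaller cube. Hence $t_\lambda=0$. This proves the first claim.

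It follows that the topological disc $\Sigma$ is subfoliated by the projections of $W^\chi$ and $W^{-\chi}$. Any two of its points are joined by a short arc of the second foliation, followed by a short arc of the first. In a smooth chart these arcs are nearly parallel to two fixed independent vectors. So all chords of $\Sigma$ are nearly parallel to the plane those vectors span. By invariance of domain, $\Sigma$ is the graph of a function over an open subset of this plane. The two foliations project to transverse foliations of that subset, with uniformly smooth leaves, and the function is uniformly smooth along them. Journ\'e's lemma completes the proof.
\end{proof}

Write $p\sim q$ if $f(p)=f(q)$ for every $f\in\mc I$. This is a closed equivalence relation, and $p\sim q$ implies $S(p)=S(q)$. The flows $\phi^\pm$ and all dilations preserve $\mc I$, so they permute the classes. Each class is invariant under $A$ and under the dilations with $\tau_{\pm\chi}=0$. By Lemmas \ref{lem:paths}(2) and \ref{lem:rho}, each class is also invariant under $\phi^\lambda$ for $\lambda\neq\pm\chi$.

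For $z=(u,s,\tau)\in\R\times\R\times\R^2$, put $B(z)=\delta_\tau\phi^+_u\phi^-_s$. By \eqref{eq:order},
\begin{equation}\label{eq:reduce}
g\delta_\tau\Phi_tp\sim B(t_\chi,t_{-\chi},\tau_\chi,\tau_{-\chi})p .
\end{equation}
The next lemma says that none of these four remaining directions is collapsed.

\begin{lemma}\label{lem:separate}
Let $p_0\in P$. If $z,z'$ are sufficiently small and $B(z)p_0\sim B(z')p_0$, then $z=z'$.
\end{lemma}

\begin{proof}
We first show that $B(z)p\not\sim p$ for all small $z\neq0$, uniformly for $p$ in a compact set. Otherwise, after bounded dilations, there are points $x_n$ and nonzero $z_n=(u_n,s_n,\tau_n)\to0$ with $B(z_n)e(x_n)\sim e(x_n)$. By \eqref{eq:relations}, for any $g\in A$,
\begin{equation}\label{eq:renorm}
B\big(e^{c_\chi(g,x_n)}u_n,\ e^{c_{-\chi}(g,x_n)}s_n,\ \tau_n\big)e(gx_n)\sim e(gx_n).
\end{equation}
After passing to a subsequence, one of three cases occurs.

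Suppose that $u_n\neq0$. Choose a positive multiple $g$ of $a$ which makes the first entry in \eqref{eq:renorm} equal to $\pm1$. The other entries still tend to zero. In the limit we find $p$ with $\phi^+_{\pm1}p\sim p$, contradicting Lemma \ref{lem:nosym}.

Suppose that $u_n=0$ and $s_n\ne0$. Negative multiples of $a$ give, in the same way, a unit frame $p$ with $\phi^-_{\pm1}p\sim p$. Renormalizing this relation by large positive multiples of $a$, we get unit frames whose classes are fixed by $\phi^-_s$ for arbitrarily small $s\neq0$. The class of a limit frame is fixed by the whole flow $\phi^-$. This contradicts Lemma \ref{lem:opposite}.

Suppose that $u_n=s_n=0$. The class of $e(x_n)$ is fixed by $\delta_\tau$ for $\tau\in\Z\tau_n$. So the class of a limit frame is fixed by $\delta_\tau$ for all $\tau$ in a line of $\R^2$. By Lemma \ref{lem:nosym}, this line is $\{0\}\times\R$, which contradicts Lemma \ref{lem:rho}.

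Now let $p=B(z)p_0$. By Lemma \ref{lem:center}, $B(z')p_0=g\delta_\tau B(z'')p$ with small parameters and $\tau_{\pm\chi}=0$. Then $B(z'')p\sim p$, so $z''=0$. Uniqueness of the local coordinates at $p_0$ gives $z=z'$.
\end{proof}

Let $Y$ be the quotient of $P/{\sim}$ by the dilations $\delta_{(0,r)}$, and write $[p]$ for the image of $p$. Define
\[ \psi^0_t[p]=[\delta_{(-t,0)}p],\qquad \pi_0(x)=[e(x)]. \]
Then $\pi_0$ is continuous and onto, and
\begin{equation}\label{eq:topfactor}
\pi_0(gx)=\psi^0_{c_\chi(g,x)}\pi_0(x).
\end{equation}
Moreover, $\pi_0$ maps each leaf of $W^\lambda$, $\lambda\neq\pm\chi$, into an orbit of $\psi^0$, with continuously varying time.

\begin{lemma}\label{lem:boxes}
The space $Y$ is a compact topological 3-manifold. It is covered by flow boxes $V\cong\Sigma\times(-\ve,\ve)$ for $\psi^0$, where $\Sigma$ is a smooth surface. If $z:V\to\Sigma$ is the transverse coordinate, then $z\circ\pi_0$ is a $C^\infty$ submersion on $\pi_0^{-1}V$. Its derivative is injective on $E^\chi\oplus E^{-\chi}$ and vanishes on the other summands of $TX$.
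\end{lemma}

\begin{proof}
The continuous functions $[p]\mapsto f(\delta_{(0,-\rho(p))}p)$, $f\in\mc I$, separate points. So $Y$ is Hausdorff, and it is compact as the image of $X$. If $q\sim p$, then by \eqref{eq:reduce} every frame near $q$ is equivalent to a frame near $p$. Hence $P\to Y$ is open.

Fix $p_0$ and consider, for small parameters, the map
\[ (u,s,t)\mapsto\psi^0_t[\phi^+_u\phi^-_sp_0]. \]
It is continuous, and it is open by \eqref{eq:reduce} and Lemma \ref{lem:coords}(2). If two points have the same image, the corresponding frames become equivalent after a dilation $\delta_{(0,r)}$. Here $r$ is small, by continuity of $\rho$. Lemma \ref{lem:separate} then shows that the two points coincide. This gives a flow box $V$, and we identify the square of pairs $(u,s)$ with the surface $\Sigma$ of Lemma \ref{lem:center}.

The map $z\circ\pi_0$ is locally constant along $\mc O$ and along $W^\lambda$, $\lambda\neq\pm\chi$. Suppose that $\pi_0(x)$ has coordinates $(u,s,t)$, and put $q_0=\phi^+_u\phi^-_sp_0$. There is a frame $q$ at $x$ with $q\sim q_0$. It can be chosen continuously in $x$, since $t$ determines $\|v_\chi\|$ and then $\rho$ determines $\|v_{-\chi}\|$. We have $\phi^\pm_rq\sim\phi^\pm_rq_0$. By Lemma \ref{lem:center}, for small $r$, the value of $z\circ\pi_0$ at $\overline{\phi^\pm_rq}$ is therefore the image of $\overline{\phi^\pm_rq_0}$ in the local leaf space of $\mc O$. So $z\circ\pi_0$ is locally uniformly $C^\infty$ along $W^{\pm\chi}$, with independent derivatives in these two directions. Journ\'e's lemma shows that it is $C^\infty$.
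\end{proof}

It remains to smooth the factor in the flow direction.

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Choose finitely many flow boxes $V_i$ as in Lemma \ref{lem:boxes}, with coordinates $(z_i,t_i)$, which cover $Y$. Choose functions $f_i(z_i,t_i)\geq0$, smooth in these coordinates and compactly supported in $V_i$, with $f=\sum f_i>0$. On overlaps, $z_j$ is locally a function of $z_i$. This function is smooth, because $z_i\circ\pi_0$ and $z_j\circ\pi_0$ are smooth submersions. Put
\[ F_i(z,t)=\int_{-\infty}^tf_i(z,r)\,dr . \]
Let $\psi$ be the reparameterization of $\psi^0$ with time element $f\,dt$.

Cover $Y$ by finitely many smaller flow boxes $V$ with two properties. First, for each $i$, either $V\subset V_i$ or $V$ misses a fixed neighborhood of the support of $f_i$. Second, some $f_i$ is positive on $\overline V$. The function
\[ \Theta_V=\sum_{i:\,V\subset V_i}F_i(z_i,t_i) \]
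increases at unit speed along $\psi$. On an overlap, $\Theta_V-\Theta_{V'}$ is a sum of terms $\pm F_i$, each evaluated outside the support of $f_i$. So it is locally a smooth function of the transverse coordinate. The transverse coordinates and the $\Theta_V$ thus form a $C^\infty$ atlas on $Y$, in which $\psi$ is a $C^\infty$ flow without fixed points.

By \eqref{eq:topfactor}, $t_i\circ\pi_0$ has the continuous positive derivative $\partial_ac_\chi$ along $\R a$. Given $\eta>0$, mollification gives a smooth function $\tilde t_i$ on $\pi_0^{-1}V_i$ which is $\eta$-close to $t_i\circ\pi_0$ and has positive derivative along $\R a$. For small $\eta$, the function
\[ \theta_i=F_i(z_i\circ\pi_0,\tilde t_i)-F_i(z_i\circ\pi_0,t_i\circ\pi_0) \]
has compact support in $\pi_0^{-1}V_i$. Extend it by zero, and put
\[ \theta=\sum_i\theta_i,\qquad \pi(x)=\psi_{\theta(x)}\pi_0(x). \]
If $\eta$ is small, the orbit segment from $\pi_0(x)$ to $\pi(x)$ lies in one of the boxes $V$. Near $x$, the transverse coordinates of $\pi$ and $\pi_0$ then agree, and
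\[ \Theta_V\circ\pi=\Theta_V\circ\pi_0+\theta=\sum_{i:\,V\subset V_i}F_i(z_i\circ\pi_0,\tilde t_i). \]
This function is smooth and, for small $\eta$, has positive derivative along $\R a$. So $\pi$ is a smooth submersion. It intertwines the action and $\psi$ through the cocycle
\[ \sigma(g,x)=\int_0^{c_\chi(g,x)}f(\psi^0_r\pi_0(x))\,dr+\theta(gx)-\theta(x). \]
For small $g$ this equals $\Theta_V(\pi(gx))-\Theta_V(\pi(x))$. Hence $\sigma$ is smooth and $\partial_a\sigma>0$.

By Lemma \ref{lem:boxes}, $d\pi$ identifies $E^\chi\oplus E^{-\chi}$ with the normal bundle of $\psi$. Since $\sigma(ta,x)/t$ lies between two positive constants, the images of the two lines are uniformly expanded and contracted by $\psi$. This characterizes the images, so they depend only on $\pi(x)$. The normal bundle of $\psi$ is thus uniformly hyperbolic, and $\psi$ is Anosov.

Finally, a finite group of isometries commuting with $A$ acts on $P\cong X\times\R^\Delta$ through the first factor. It commutes with $A$ and with dilations, and it preserves $\mc I$. So it acts on $Y$, commutes with $\psi^0$, and makes $\pi_0$ equivariant. Enlarge the family $(V_i,z_i,t_i,f_i,\tilde t_i)$ by all of its translates under the group. Then $f$, $\theta$ and $\sigma$ are invariant.
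\end{proof}

\section{Proofs of the rigidity theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $a$ and the metric on $X$ as in Section \ref{sec:flows}. Consider all finite normal covers of $X$ on which the coarse Lyapunov distributions are orientable.

Suppose that one of them has a flexible weight. Apply Theorem \ref{thm:factor} with the deck group, so that $\sigma$ descends to $X$. Write $A=\R a\oplus A'$, and let $g'$ be the $A'$-component of $g$. Then $\hat\sigma(g,x)=\sigma(g,x)a+g'$ is a smooth $A$-valued cocycle. Since $\partial_a\sigma$ is bounded below by a positive constant, each $\hat\sigma(\cdot,x)$ is a diffeomorphism of $A$. By the cocycle identity, $\alpha'(\hat\sigma(g,x))x=gx$ defines a time change, as in \cite[Lemma 2.4]{V}. On the cover, $\pi\circ\alpha'(ta+g')=\psi_t\circ\pi$. This is alternative (1).

Otherwise Corollary \ref{cor:rigid} applies to all these covers, and $\alpha$ is totally Cartan. Every finite cover of $X$ is a quotient of one of them. Averaging transfer functions over fibers proves the cocycle statement in (2).

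We claim that this cocycle statement excludes both alternative (1) and the non-Kronecker factors of Theorem \ref{thm:SV}. That theorem then shows that $\alpha$ is algebraic, and the proof is complete.

In either situation there is a submersion $\pi$ from a finite cover of $X$ to a manifold $Y$ on which some $\R\times\T^m$ acts with more than one orbit. It satisfies $\pi(gx)=\sigma(g,x)\pi(x)$ for a smooth $\R\times\T^m$-valued cocycle $\sigma$, and each $\sigma(\cdot,x)$ is onto. Compact $A$-orbits are dense, so two of them, $O_0$ and $O_1$, have disjoint images. Choose a smooth $\T^m$-invariant function $f$ on $Y$ equal to $i$ on $\pi(O_i)$. Let $\sigma_1$ be the $\R$-component of $\sigma$ and $\psi$ the corresponding flow. The smooth cocycle
\[ \beta(g,x)=\int_0^{\sigma_1(g,x)}f(\psi_t\pi(x))\,dt \]
vanishes over $O_0$ and is unbounded over $O_1$. It is therefore not cohomologous to a linear functional.
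\end{proof}

For Theorem \ref{thm:discrete}, we must show that the suspension of a discrete action cannot hide its factors. In the next two lemmas, $X$ is the suspension of a Cartan action of a lattice $\Gamma\subset A$ on $M$, and it satisfies the assumptions of Section \ref{sec:flows}. We take $a\in\Gamma$ and regard $M$ as a fiber of $X\to A/\Gamma$. It is saturated by every $W^\lambda$.

\begin{lemma}\label{lem:tori}
Let $\chi\in\Delta^+$ be flexible, and let $x_0\in M$ be fixed by $b=ma$, $m\geq1$. Then the set $C$ of points joined to $x_0$ by paths in leaves of $W^{\pm\chi}$ is a smooth $b$-invariant 2-torus tangent to $E^\chi\oplus E^{-\chi}$. No nonzero class in $H^1(C,\R)$ is fixed by $b$.
\end{lemma}

\begin{proof}
Since $b$ has finitely many fixed points in $M$, the stabilizer $\Gamma_0$ of $x_0$ is a lattice. The maps $\lambda_0=c_\lambda(\cdot,x_0)$ are homomorphisms on $\Gamma_0$. By \eqref{eq:topfactor}, the values of $\chi_0$ are periods of $\pi_0(x_0)$, so they form an infinite cyclic group. Thus $\ker\chi_0$ has corank one.

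By Lemma \ref{lem:rho}, $(-\chi)_0$ vanishes on $\ker\chi_0$. For $\lambda\neq\pm\chi$, the signs of Anosov elements show that $\lambda_0$ is not proportional to $\chi_0$. So there is $g\in\ker\chi_0$ with $\lambda_0(g)\neq0$ for all $\lambda\neq\pm\chi$. Put $\tau=c(g,x_0)$ and
\[ C'=\{x\in M: g\,e(x)=\delta_\tau e(x)\}. \]
This set is compact and $\Gamma$-invariant. It is saturated by $W^{\pm\chi}$, since $\phi^\pm$ commutes with both $g$ and $\delta_\tau$. If $x\in C'$ and $t$ is small, then $g$ maps $\overline{\Phi_te(x)}$ to $\overline{\Phi_{e^\tau t}e(x)}$. This point is therefore fixed only if $t_\lambda=0$ for all $\lambda\neq\pm\chi$. By Lemma \ref{lem:center}, $C'$ is a closed smooth surface, possibly disconnected, and $C$ is its component through $x_0$.

The tangent bundle of $C$ is trivial, so $C$ is a torus. The restriction $b|_C$ is Anosov, so it acts hyperbolically on $H^1(C,\R)$ \cite{Fr}.
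\end{proof}

\begin{lemma}\label{lem:exact}
Every smooth closed 1-form $\omega$ on $X$ is exact on $M$.
\end{lemma}

\begin{proof}
Let $\beta(g,x)$ be the integral of $\omega$ along the orbit segment from $x$ to $gx$. This is a smooth cocycle, and $d(\beta(g,\cdot))=g^*\omega-\omega$. Apply Proposition \ref{prop:product} to $\beta$ and to the zero cocycle. This gives invariant systems $S_\lambda$ and $S^0_\lambda$ for $\lambda\in\Delta^+$. Put $K_\lambda=J_{S_\lambda}-J_{S^0_\lambda}$, which vanishes unless $\lambda$ is flexible. By \eqref{eq:decomposition}, there is a linear functional $L$ with
\begin{equation}\label{eq:difference}
\beta(g,x)+L(g)=\sum_{\lambda\text{ flexible}}K_\lambda(g,x)+O(1).
\end{equation}

Let $x_0\in M$ be fixed by $b=ma$. The value at $e(x_0)$ of any invariant system $S$ along $\lambda$ is fixed by the dilation $e^{c_\lambda(b,x_0)}$. So $J_S(nb,x_0)$ is linear in $n$. We claim that $K_\chi(b,x_0)=0$ for each flexible $\chi$. Let $C$ be the torus of Lemma \ref{lem:tori}, and let $x\in W^\chi(x_0)$. Error terms below may depend on $x$, but not on $n$.

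The class of $\omega|_C$ is $b$-invariant, hence zero. So $\beta(b,\cdot)|_C$ is a constant plus a coboundary, and
\[ \beta(nb,x)=\beta(nb,x_0)+O(1). \]

Next let $\lambda\neq\chi$ be flexible. The map $\pi_0$ associated with $\lambda$ sends $C$ into a single closed orbit. We regard it as a circle-valued map $\vartheta$, with $\vartheta(by)=\vartheta(y)+c_\lambda(b,y)$. Its class is $b$-invariant, so it lifts to $\R$. Hence $c_\lambda(nb,x)=c_\lambda(nb,x_0)+O(1)$. By Lemma \ref{lem:paths}(2), the value at $e(x)$ of an invariant system along $\lambda$ is a dilate of its value at $e(x_0)$. It follows that
\[ K_\lambda(nb,x)=K_\lambda(nb,x_0)+O(1). \]

Comparing \eqref{eq:difference} at $x$ and at $x_0$, we get $K_\chi(nb,x)=nK_\chi(b,x_0)+O(1)$. Let $\nu,\nu^0$ represent $S_\chi(e(x_0))$ and $S^0_\chi(e(x_0))$. We have shown that every $t\in\R$ is the center of intervals $I_n$, shrinking to $t$, with
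\[ \log\frac{\nu^0(I_n)}{\nu(I_n)}=nK_\chi(b,x_0)+O(1). \]
By the differentiation theorem for Radon measures, this ratio is bounded for $\nu$-almost every $t$, and its inverse is bounded for $\nu^0$-almost every $t$. This proves the claim.

Now \eqref{eq:difference} gives $\beta(ma,x_0)=-mL(a)$ at every periodic point of $a$ in $M$. These points are dense, so $a$ is transitive on $M$. By the smooth Liv\v{s}ic theorem \cite{LMM}, $\beta(a,\cdot)+L(a)=u\circ a-u$ on $M$ for a smooth function $u$. The form $\omega|_M-du$ is then invariant under an Anosov diffeomorphism, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
The periodic points of a transitive Anosov element are dense and have finite $\Z^\ell$-orbits. After passing to a finite cover $M$ and a finite index subgroup $\Gamma$, we are therefore in the setting of the last two lemmas.

Suppose that some $\chi\in\Delta^+$ is flexible. Take $\pi$, $\psi$ and $\sigma$ from Theorem \ref{thm:factor}, and $C$ and $b$ from Lemma \ref{lem:tori}. The map $(x,t)\mapsto\pi((tb)x)$ is a local diffeomorphism from the mapping torus of $b|_C$ to $Y$, so it is a finite covering. Summing $dt$ over its sheets gives a closed form with integral periods which is positive on the flow. Write it as $d\vartheta$, with $\vartheta:Y\to\R/\Z$. Reparameterize $\psi$ so that $\vartheta$ increases at unit speed, and change $\sigma$ accordingly.

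By Lemma \ref{lem:exact}, $\vartheta\circ\pi|_M$ lifts to a smooth function $h:M\to\R$. Then $\pi'(x)=\psi_{-h(x)}\pi(x)$ is a submersion from $M$ onto a component of the surface $\vartheta^{-1}(0)$. For $g\in\Gamma$,
\[ \pi'(gx)=\psi_{n(g)}\pi'(x),\qquad n(g)=\sigma(g,x)+h(x)-h(gx). \]
The number $n(g)$ is an integer, so it does not depend on $x$. It defines a homomorphism, which is nonzero because $\sigma(ma,x)\to\infty$. This is a rank one factor, contrary to the hypothesis.

So no weight is flexible, and the action is totally Cartan by Corollary \ref{cor:rigid}. It is cone transitive because it has a transitive Anosov element. A factor in the sense of Theorem \ref{thm:SV} would be a rank one factor in our sense after passing to a finite index subgroup. That theorem therefore applies.
\end{proof}

\section{Construction of the examples}

A volume-preserving Anosov action of $\R^k$ is ergodic \cite{PS}. Applying the ergodic theorem to parallelepipeds in a small cone of Anosov elements shows that it is cone transitive.

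The first example is a flat torus bundle in the spirit of Tomter's algebraic Anosov flows \cite{T}, with a Hitchin representation as part of its monodromy.

\begin{proof}[Proof of Theorem \ref{thm:examples}(1)]
By \cite{LRT}, there is a closed hyperbolic surface $\Lambda\backslash\mathbb H^2$ with a Hitchin representation $\Lambda\to SL(3,\Z)$ whose image is Zariski dense. We identify $\Lambda$ with its image. By \cite{La}, the associated flat $\R^3$-bundle over the unit tangent bundle has a dominated splitting $L_1\oplus L_2\oplus L_3$ for the lifted geodesic flow.

Choose continuous norms on the $L_i$ whose product is the flat volume, and average their logarithms along long orbit segments. The infinitesimal expansion rates $\ell_i$ are then continuous, with $\ell_1>\ell_2>\ell_3$ and $\ell_1+\ell_2+\ell_3=0$. Hence $v=(\ell_1-\ell_3)/3$ satisfies $\ell_1>v>\ell_2>-v>\ell_3$. Approximate $v$ by a smooth function with the same property, and use it as a time element. We get a smooth volume-preserving Anosov flow $f_t$, for which the rates satisfy
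\[ \ell_1>1>\ell_2>-1>\ell_3 . \]

Let $Q\in SL(2,\Z)$ have eigenvalues $e^{\pm h}$, $h>0$, and let $\T^6=(\R^3\otimes\R^2)/(\Z^3\otimes\Z^2)$. Let $X$ be the quotient of $T^1\mathbb H^2\times\R\times\T^6$ by the action of $\Lambda\times\Z$ given by
\[ (\gamma,n)(y,r,w)=(\gamma y,\ r+nh,\ (\gamma\otimes Q^n)w). \]
Then $\alpha(t,s)(y,r,w)=(f_ty,r+s,w)$ defines a volume-preserving $\R^2$-action on $X$.

There are eight invariant line bundles transverse to its orbits. Two are the unstable and stable bundles of $f$. The others, $E_{i,\pm}$, are the tensor products of $L_i$ with the eigenlines of $Q$. On $E_{i,\pm}$, the element $(t,s)$ has infinitesimal rate $t\ell_i\pm s$. For small $\ve>0$, the following four elements are therefore Anosov, with the indicated signs.
\[
\begin{array}{c|cccccccc}
 & E_{1,+}&E_{2,+}&E_{3,+}&E_{1,-}&E_{2,-}&E_{3,-}&E^u_f&E^s_f\\ \hline
(1,1)&+&+&-&+&-&-&+&-\\
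(1,-1)&+&-&-&+&+&-&+&-\\
(\ve,1)&+&+&+&-&-&-&+&-\\
(\ve,-1)&-&-&-&+&+&+&+&-
\end{array}
\]
The columns are distinct, so $\alpha$ is Cartan.

The images of $E_{2,\pm}$ in $TX/T\mc O$ are invariant under the linear holonomy of $\mc O$, hence under every time change. On a compact orbit $O$, the logarithm of this holonomy defines classes $\lambda^\pm_O\in H^1(O,\R)$. They do not depend on the parameterization.

Suppose that a time change $\alpha'$ is totally Anosov. Use it to identify each $H^1(O,\R)$ with $(\R^2)^*$. Let $g$ be Anosov for $\alpha'$. Over a compact orbit, the image of $E_{2,+}$ lies in the image of the stable or the unstable bundle of $g$, according to the sign of $\lambda^+_O(g)$. Compact orbits are dense and $X$ is connected, so this sign is independent of $O$. Since such $g$ are dense, all the $\lambda^+_O$ lie on one ray. The same holds for the $\lambda^-_O$. Consequently, the sign of $\lambda_O^+\wedge\lambda_O^-$, with respect to a fixed orientation of $T\mc O$, is independent of $O$.

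Now take the compact orbit in the zero section over the closed geodesic of $\gamma\in\Lambda$. Let $\bar\ell_2(\gamma)$ be the mean of $\ell_2$ on it. In the parameterization given by $\alpha$,
\[ \lambda^+_O\wedge\lambda^-_O=(\bar\ell_2(\gamma)\,dt+ds)\wedge(\bar\ell_2(\gamma)\,dt-ds)=-2\bar\ell_2(\gamma)\,dt\wedge ds . \]
By Zariski density, some $\gamma$ has no eigenvalue $\pm1$. Then $\bar\ell_2(\gamma)$ and $\bar\ell_2(\gamma^{-1})$ are nonzero and have opposite signs, a contradiction.

For $k>2$, take the product with $k-2$ geodesic flows of hyperbolic surfaces. The same argument applies after including the classes of their unstable bundles in the wedge product.
\end{proof}

The second example is Vinhage's construction \cite{V}, with one cocycle chosen to come from a circle-valued map.

\begin{proof}[Proof of Theorem \ref{thm:examples}(2)]
Let $\alpha_0$ be the product of the geodesic flow of a hyperbolic surface, on $Y_1$, and the unit suspension of a hyperbolic automorphism of $\T^2$, on $Y_2$. Let $\vartheta_2:Y_2\to\R/\Z$ be the projection. Let $\vartheta_1:Y_1\to\R/\Z$ be a smooth map representing a primitive class, and let $\theta_1(s,x_1)$ be its real increment along the geodesic flow. Let $\theta_2$ be a small smooth cocycle over the second flow, with different means on two closed orbits. For a large integer $N$, put
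\[ \beta(s,t;x)=\big(s+\theta_2(t,x_2),\ t+\theta_1(s,x_1)/N\big). \]
By \cite[Lemma 2.4]{V}, $\alpha(\beta(g,x))x=\alpha_0(g)x$ defines a time change. It preserves a volume. It is Cartan because it is $C^1$-close to $\alpha_0$.

The map $\vartheta=\vartheta_1+N\vartheta_2$ satisfies $\vartheta(\alpha(s,t)x)=\vartheta(x)+Nt$. So $\alpha$ is the suspension of a volume-preserving Cartan action of $\R\times\frac1N\Z$ on the connected 5-manifold $M=\vartheta^{-1}(0)$.

On a product of closed orbits, let $r_1$ and $r_2$ be the means of $\theta_1/N$ and $\theta_2$. The kernels of the Lyapunov functionals of $\alpha$ there are spanned by $(1,r_1)$ and $(r_2,1)$. Both means are small, and both vary with the closed orbits. So there are two compact orbits with no kernel in common. In particular, the action on $M$ is not algebraic. By \cite[Lemmas 4.1 and 4.3]{V}, every rank one factor of $\alpha$ is a circle flow.

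A rank one factor of the action on $M$ extends to one of $\alpha$, after suspending it if it is a diffeomorphism. It must therefore be a circle flow on which $\R\times\{0\}$ acts nontrivially. Pull back its time form and average over the sheets of the finite cover involved. We get a closed form $\omega$ on $Y_1\times Y_2$ with constant values $\sigma_1\neq0$ and $\sigma_2$ on the generators of $\alpha$.

Let $\gamma$ be a closed geodesic of length $l$, let $\bar\gamma$ be its reverse, and fix $y\in Y_2$. The cycle $(\gamma+\bar\gamma)\times\{y\}$ is zero in real homology. The total $\alpha$-time along it is thus $(2l,0)$, so the integral of $\omega$ over it is $2\sigma_1l\neq0$. This is a contradiction.
\end{proof}

\section{Remarks on the theorems and conjecture}

The first alternative of Theorem \ref{thm:main} is visible in the topology of $X$. This gives a rigidity statement with no hypothesis on factors.

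\begin{corollary}
If $\pi_1(X)$ has property (T), then every cone transitive Cartan action of $\R^k$ on $X$ is algebraic.
\end{corollary}

\begin{proof}
Otherwise a finite cover of $X$ fibers over a 3-manifold $Y$ carrying an Anosov flow. Then a finite index subgroup of the infinite group $\pi_1(Y)$ has property (T). This is impossible by \cite{Fu} and geometrization.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:examples} show that the Anosov elements of a cone transitive Cartan action are automatically dense unless its orbit foliation has an Anosov flow as a factor, up to finite cover. When it does have one, Hitchin representations produce actions that the structure theorem of \cite{SV} does not describe, even after a time change.

\begin{question}
Up to finite covers and time changes, is every cone transitive Cartan action a bundle of homogeneous spaces, with affine fiber maps, over an action built from Anosov flows on 3-manifolds?
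\end{question}

We have not proved anything about Anosov actions with higher-dimensional coarse Lyapunov foliations. Our arguments use both the affine structure of one-dimensional leaves and the transport of line bundles along stable and unstable leaves. Cone transitivity enters Sections \ref{sec:flows}--\ref{sec:factors} only through Lemma \ref{lem:minimal}, and we do not know whether it is needed.

\begin{question}
Does Theorem \ref{thm:main} hold without any transitivity assumption?
\end{question}

\end{document}
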